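\documentclass[12pt]{article}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{pro}[thm]{Proposition}
\newtheorem*{Mthm}{Main Theorem}
\theoremstyle{definition}
\newtheorem{defi}[thm]{Definition}
\theoremstyle{remark}
\newtheorem*{rem}{Remark}

\newcommand{\z}{\mathbb{Z}}
\newcommand{\q}{\mathbb{Q}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\br}{\mathrm{Br}\,}
\newcommand{\brnr}{\mathrm{Br}_{\mathrm{nr}}\,}
\newcommand{\bra}{\mathrm{Br}_1\,}
\newcommand{\BM}{(k_\Omega)^{\mathrm{Br}}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\PGL}{\mathrm{PGL}}
\newcommand{\sln}{\mathrm{SL}_n}
\newcommand{\pic}{\mathrm{Pic}\,}
\newcommand{\gal}{\mathrm{Gal}}
\newcommand{\aut}{\mathrm{Aut}}
\newcommand{\out}{\mathrm{Out}}
\newcommand{\Hom}{\mathrm{Hom}}
\newcommand{\ab}{\mathrm{ab}}
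\newcommand{\nil}{\mathrm{nil}}
\newcommand{\odd}{\mathrm{odd}}
\newcommand{\cN}{\mathcal{N}}

\title{The Hasse principle and weak approximation for homogeneous spaces: reduction to nilpotent extensions of simple groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
The Brauer-Manin obstruction is expected to control both the Hasse principle and weak approximation for homogeneous spaces of connected linear groups over a number field $k$. We prove that both statements follow from the one on weak approximation for the quotients $\sln/F$, where $F$ is an extension of a simple finite $k$-group by a finite nilpotent group. If $k$ is totally imaginary, extensions by abelian groups suffice.\\

{\bf MSC classes (2020):} 14M17, 14G12, 12G05.
\end{abstract}

\section{Introduction}
Let $k$ be a number field and let $V$ be a homogeneous space of a connected linear $k$-group $G$. A conjecture of Colliot-Th\'el\`ene (cf.~\cite{CT}) predicts that $V(k)$ is dense in the Brauer-Manin set of $V$. This contains two assertions. The first one concerns the \emph{Hasse principle}: if the Brauer-Manin set is non-empty, then $V$ has a $k$-point. The second one concerns \emph{weak approximation} and only deals with the spaces $V=G/H$ that already have a $k$-point.

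Both assertions hold for connected stabilizers, by work of Sansuc and Borovoi (cf.~\cite{San,Bor}). For homogeneous spaces of $\sln$ with finite stabilizers, they were proved by Borovoi in the abelian case, by Harpaz and Wittenberg in the supersolvable case (cf.~\cite{HW}) and, in a recent preprint, by Demeio in the solvable case (cf.~\cite{Dem}). For non-solvable stabilizers only particular families are understood (see for instance \cite{BN}), and the general case would solve the inverse Galois problem.

Two general reductions are known. Lucchini Arteche proved in \cite{LA15} that the assertion on weak approximation holds for every $G/H$ if it holds for $\sln/F$ for every finite $k$-group $F$. Demarche and Lucchini Arteche then proved in \cite{DLA} that both assertions hold in general if both hold for every homogeneous space of $\sln$ with finite stabilizer. These results need all finite groups, and the second one has to assume the assertion on the Hasse principle in order to extend it.\\

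In this article we weaken the hypothesis of the first reduction and obtain from it the conclusion of the second. A non-trivial finite $k$-group is said to be \emph{simple} if its only normal $k$-subgroups are $1$ and itself. Its group of geometric points is then a power $S^r$ of a finite simple group.

\begin{Mthm}[Consequence of Theorem \ref{MainThm}]
Assume that the Brauer-Manin obstruction to weak approximation is the only one for $\sln/F$ whenever the finite $k$-group $F$ is an extension of a simple $k$-group by a nilpotent group. Then the Brauer-Manin obstruction to the Hasse principle and to weak approximation is the only one for every homogeneous space of a connected linear $k$-group, with arbitrary stabilizers.

If $k$ is totally imaginary, the same holds with ``abelian'' in place of ``nilpotent''.
\end{Mthm}

In particular, the assertion on weak approximation implies the one on the Hasse principle. Moreover, the conjecture breaks up into one statement for each finite simple group $S$. Those with $S$ cyclic follow from Demeio's theorem, and among the others a given space $G/H$ only needs those in which $S$ is a composition factor of the group of components of $H$. We do not know whether the nilpotent kernel can be removed altogether, and the conjecture itself remains open.\\

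The proof fibers a homogeneous space over one with simple stabilizer. Weak approximation on the base controls a rational point at finitely many places, whereas the arithmetic of the fiber depends on all of them. We therefore apply the hypothesis to auxiliary homogeneous spaces above the base, built in such a way that a point lifting to them is automatically well behaved at the remaining places.

Section \ref{prel} sets up the dictionary between homogeneous spaces and gerbes. Section \ref{weil} contains our main tool, Weil restriction along an \'etale algebra having a factor of degree one at almost every place. It is what provides the auxiliary spaces with rational points and with Brauer-Manin points. In section \ref{tame} we show that nilpotent extensions suffice to impose the local conditions we need. In section \ref{simple} we find a first rational point on the base, using the classification of finite simple groups. The Main Theorem is proved in section \ref{proof}, and section \ref{cons} gives two consequences.

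\section{Notations and preliminaries}\label{prel}
We denote by $\Gamma$ the absolute Galois group of $k$, by $\Omega$ its set of places and by $\Gamma_v\subset\Gamma$ a decomposition group at $v\in\Omega$. The letter $\Sigma$ always stands for a finite set of places. For a finite group $F$ we put $\hat F=\Hom(F,\mu_\infty)$. If $A$ is a finite $\Gamma$-module, then the map
\begin{equation}\label{real}
H^i(k,A)\to\prod_{v\text{ real}}H^i(k_v,A)
\end{equation}
is surjective for $i=1,2$ and bijective for $i=3$ (cf.~\cite[\S2.2]{HLL} and \cite[I.4.10, I.4.16]{Mil}).

\subsection{The Brauer-Manin obstruction}
Let $V$ be a smooth, geometrically unirational $k$-variety. Its unramified Brauer group $\brnr V$ is finite modulo constants. We denote by $V\BM$ the set of elements of $\prod_vV(k_v)$ orthogonal to $\brnr V$, and we say that $V$ \emph{satisfies BM} if $V(k)$ is dense in this set. We will use two results of Harari (cf.~\cite[Thm.~2.1.1, Cor.~2.6.1]{Har} or \cite[\S13.4]{CTS}).
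\begin{itemize}
\item A class in $\br V$ is unramified if and only if it vanishes on $V(k_v)$ for almost all $v$.
\item (Formal lemma) If $B\subset\br V$ is a subgroup which is finite modulo constants, then any element of $V\BM$ can be modified outside $\Sigma$ so as to become an adelic point orthogonal to $B$.
\end{itemize}
Here are the two known reductions. We write $H^{\mathrm f}$ for the group of connected components of $H$.

\begin{thm}\label{known}
\begin{itemize}
\item[(i)] \cite[Thm.~14]{LA15} Given $G/H$ with $G$ connected linear, there is a finite $k$-group $F$, extension of $H^{\mathrm f}$ by an abelian group, such that $G/H$ satisfies BM if $\sln/F$ does.
\item[(ii)] \cite[Thm.~1.1]{DLA} If all homogeneous spaces of the groups $\sln$ with finite stabilizers satisfy BM, then so do all homogeneous spaces of connected linear $k$-groups.
\end{itemize}
\end{thm}

\subsection{Homogeneous spaces and gerbes}
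By a \emph{gerbe} we mean an extension of profinite groups $1\to F\to E\to\Gamma\to1$ with $F$ finite. The group $F$ is its \emph{band}, and morphisms are homomorphisms over $\Gamma$. If $K$ is a field containing $k$, a \emph{$K$-point} of $E$ is a continuous homomorphism $\Gamma_K\to E$ lifting $\Gamma_K\to\Gamma$, and $E(K)$ is the set of these up to conjugation by $F$. This notation extends to products of fields. We say that $E$ is \emph{neutral} if $E(k)\neq\emptyset$, and that it \emph{has real points} if $E(k_v)\neq\emptyset$ for every real $v$. If $E\to Q$ is a surjection of gerbes with kernel $N$ and $\sigma$ is a $k$-point of $Q$, the \emph{fiber} $E_\sigma$ is the preimage of $\sigma(\Gamma)$. It is a gerbe with band $N$.

Let $V$ be a homogeneous space, with finite stabilizers, of a product $G$ of Weil restrictions of special linear groups. Then $E=\pi_1(V)$ is a gerbe whose band is the geometric stabilizer, and there are identifications
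\[E(K)=V(K)/G(K),\qquad \br E:=H^2(E,\mu_\infty)=\br V,\]
compatible with evaluation. Every gerbe arises in this way with $G=\sln$, and the neutral ones are those of the quotients $\sln/F$ by finite $k$-groups (cf.~\cite[\S\S2--3]{DLA} and \cite{PS}). By Harari's criterion, $\brnr E:=\brnr V$ and the set $E\BM$ only depend on $E$ and are functorial. Since $G$ has weak approximation and the orbits of $G(k_v)$ are open, $V$ satisfies BM if and only if, for every $x\in E\BM$ and every $\Sigma$, some element of $E(k)$ agrees with $x$ on $\Sigma$. We then say that $E$ satisfies BM.

This holds if $F$ is abelian (cf.~\cite{Bor}). It also holds if $E$ is \emph{supersolvable}, that is, if $F$ has a filtration by normal subgroups of $E$ with cyclic quotients (cf.~\cite[Thm.~B]{HW}).

Let $\bra E$ be the kernel of $\br E\to H^2(F,\mu_\infty)$. As $H^3(k,\mu_\infty)=0$, we have an exact sequence
\[\br k\to\bra E\to H^1(k,\hat F)\to0.\]
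If $\beta\in\bra E$ has class $a\in H^1(k,\hat F)$ and $y,y'$ are $k_v$-points of $E$, then
\begin{equation}\label{cup}
\beta(y')-\beta(y)=\pm\,a\cup d,
\end{equation}
where $d\in H^1(k_v,F^\ab)$ is the class of $g\mapsto y'(g)y(g)^{-1}$. By a result of Bogomolov, $\brnr E\subset\bra E$ if every Sylow subgroup of $F$ has an abelian normal subgroup with cyclic quotient (cf.~\cite[Lem.~4.9]{Bog}).

If $U\subset E$ is an open normal subgroup with $U\cap F=1$, whose image in $\Gamma$ is $\Gamma_M$, then $E=\bar E\times_{\gal(M/k)}\Gamma$ with $\bar E=E/U$. We call $\bar E$ a \emph{model of $E$ of level $M$}. Let $v$ be a finite place, unramified in $M$, whose residue cardinality $q_v$ is prime to $|\bar E|$. The $k_v$-points of $E$ are then given by the \emph{tame pairs}, that is, the pairs $(\tau,\varphi)\in F\times\bar E$ with $\varphi$ above the Frobenius and $\varphi\tau\varphi^{-1}=\tau^{q_v}$. The following lemma is classical (cf.~\cite{Eke}).

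\begin{lem}\label{hilbert}
Assume that $E$ satisfies BM. Let $x\in E\BM$ and let $\bar E$ be a finite quotient of $E$. Then there is a $k$-point $\sigma$ agreeing with $x$ on $\Sigma$ such that $\sigma(\Gamma)$ surjects onto $\bar E$.
\end{lem}

\begin{proof}
We may assume that $\bar E$ is a model. Outside a finite set of places, $x$ can be changed freely without leaving $E\BM$. By Chebotarev's theorem, every conjugacy class of $\bar E$ is the Frobenius class of an unramified local point at infinitely many places. Prescribing one such point for each class, we obtain an image that meets all the classes, hence is the whole group.
\end{proof}

\section{Weil restriction along covering algebras}\label{weil}

\begin{defi}
A finite \'etale $k$-algebra $K$ is \emph{covering} if $K\otimes_kk_v$ has a factor $k_v$ for almost all $v$.
\end{defi}

A tensor product of covering algebras is covering. If $M/k$ is finite Galois, then the product $K_M$ of the fields $M^D$, over all cyclic subgroups $D\subset\gal(M/k)$, is covering.

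\begin{lem}\label{cover}
If $E$ is a gerbe with real points, then $E(K_M)\neq\emptyset$ for all large enough $M$. If $E$ is a gerbe over $k_v$ with $v$ finite, then $E(K_M\otimes_kk_v)\neq\emptyset$ for all large enough $M$.
\end{lem}

\begin{proof}
Let $\Delta$ be $\Gamma$ in the first case and $\Gamma_v$ in the second. A procyclic subgroup of $\Delta$ is either torsion-free, hence projective, or generated by a complex conjugation. So $E$ splits over it, and therefore over an open subgroup containing it. Finitely many of these open subgroups cover $\Delta$. Take $M$ such that $\Delta\cap\Gamma_M$ lies in all of them. Then $E$ splits over every closed subgroup of $\Delta$ with cyclic image in $\gal(M/k)$.
\end{proof}

Let $f:E'\to E$ be a surjection of gerbes. For a non-zero finite \'etale $k$-algebra $K$, put
\[R_K(E'/E):=R_{K/k}(E'_K)\times_{R_{K/k}(E_K)}E,\]
where $R_{K/k}$ is the Weil restriction of gerbes (cf.~\cite{Sti} for its description in terms of groups). The following properties are formal.
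\begin{itemize}
\item The band of $R_K(E'/E)$ is the $[K:k]$-fold fiber power of the band of $E'$ over that of $E$. There is a diagonal morphism $\delta:E'\to R_K(E'/E)$ over $E$.
\item A point of $E$ over $k$ (resp.~$k_v$) lifts to $R_K(E'/E)$ if and only if it lifts to $E'$ over $K$ (resp.~$K\otimes_kk_v$).
\item The construction commutes with base change on $E$, and we have $R_{K'}(R_K(E'/E)/E)=R_{K\otimes K'}(E'/E)$.
\end{itemize}
Geometrically, let $X'$ and $X$ be homogeneous spaces of $\SL_a$ and $\SL_b$ with gerbes $E'$ and $E$. The graph of $f$ defines a finite \'etale cover $Y$ of $X'\times X$, which is a homogeneous space of $\SL_a\times\SL_b$ with gerbe $E'$. The map $Y\to X$ is smooth and its fibers are homogeneous spaces of $\SL_a$. Then $R_K(E'/E)$ is the gerbe of the Weil restriction of $Y_K$ along $X_K\to X$, which is a homogeneous space of $R_{K/k}\SL_a\times\SL_b$.

\begin{lem}\label{vertical}
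There is a covering algebra $K$ such that $\delta^*\,\brnr R_K(E'/E)\subset f^*\br E$.
\end{lem}

\begin{proof}
Put $L=k(X)$ and let $Z$ be a smooth projective compactification of the generic fiber of $Y\to X$. The variety $\bar Z=Z_{\bar L}$ is unirational. Hence it is simply connected, $\pic\bar Z$ is free of finite type and $\br\bar Z$ is finite. The group $P=H^2(\bar Z,\mu_\infty)$ is an extension of $\br\bar Z$ by $\pic\bar Z\otimes\q/\z$. It follows that $\Gamma_L$ acts on $P$ through a finite quotient $\gal(L'/L)$, and that the image of $\pic Z\otimes\q/\z$ in $P^{\Gamma_L}$ has finite index $n$.

Choose an extension $M/k$ with group $(\z/n)^2$, linearly disjoint from the algebraic closure of $k$ in $L'$, and put $K=K_M=\prod_ik_i$. Each $[k_i:k]$ is divisible by $n$, and $P^{\Gamma_{k_iL}}=P^{\Gamma_L}$.

A class $\beta\in\brnr R_K(E'/E)$ gives a Brauer class on $Z_1=R_{K\otimes L/L}(Z_{K\otimes L})$, which we lift to $\beta'\in H^2(Z_1,\mu_\infty)$. By the K\"unneth formula,
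\[H^2(\bar Z_1,\mu_\infty)^{\Gamma_L}=\bigoplus_iP^{\Gamma_{k_iL}}=\bigoplus_iP^{\Gamma_L},\]
and the diagonal $Z\to Z_1$ induces on this group the map $(p_i)\mapsto\sum_i[k_i:k]p_i$. The image of $\delta^*\beta'$ in $P$ therefore comes from $\pic Z\otimes\q/\z$. Since $H^1(\bar Z,\mu_\infty)=0$, the kernel of $H^2(Z,\mu_\infty)\to P$ comes from $\br L$. Thus $\delta^*\beta$ is, on the generic fiber, the pullback of some $\gamma\in\br L$. Finally, $Y\to X$ is smooth with geometrically integral fibers and $\delta^*\beta\in\br Y$, so $\gamma$ has no residues on $X$. By purity, $\gamma\in\br X$.
\end{proof}

Brauer-Manin points do not lift along surjections of gerbes in general. After a Weil restriction, only the real places can prevent it.

\begin{pro}\label{lift}
Let $f:E'\to E$ be a surjection of gerbes and let $x\in E\BM$ be a family whose real components lift to $E'$. For every $\Sigma$, there are a covering algebra $K$ and an element of $R_K(E'/E)\BM$ whose image in $E$ agrees with $x$ on $\Sigma$.
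\end{pro}

\begin{proof}
We may assume that $\Sigma$ contains the archimedean places. The kernel of $f^*$ on Brauer groups is finite by the inflation-restriction sequence, so $B=(f^*)^{-1}(\brnr E')$ is finite modulo constants. By the formal lemma, we may assume that $x$ comes from an adelic point of $X$ orthogonal to $B$. By the Lang-Weil estimates and Hensel's lemma, $x_v$ lifts to $E'$ for almost all $v$. Apply Lemma \ref{cover} to the fibers above the remaining $x_v$. We get a covering algebra $K_0$ such that $x$ lifts to a family $y$ of local points of $E_0=R_{K_0}(E'/E)$.

Let $K_1$ be given by Lemma \ref{vertical} for $E_0\to E$ and put $K=K_0\otimes K_1$. Let $\beta$ be an unramified class on $R_K(E'/E)=R_{K_1}(E_0/E)$. Its pullback to $E_0$ comes from some $\gamma\in\br E$. Pulling back further along $E'\to E_0$, we see that $\gamma\in B$. The pairing of $\delta(y)$ with $\beta$ equals that of $x$ with $\gamma$, which is zero.
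\end{proof}

\section{Tame local points}\label{tame}
For $q\in\hat\z^*$, let $\Theta_q=\hat\z\rtimes\hat\z$ be the profinite group with generators $\tau,\varphi$ and relation $\varphi\tau\varphi^{-1}=\tau^q$. We write $g_\ell$ for the $\ell$-primary component of an element $g$.

Let $\Pi^0$ be a free product of finitely many copies of $\z$ and $\z/2$, and let $\Pi$ be its profinite completion. Let $R$ be an open normal subgroup containing none of the factors $\z/2$, so that $R$ is a free profinite group. Denote by $R(\ell)$ its maximal pro-$\ell$ quotient. Let $\Pi^{(\ell)}$ and $\Pi^\nil$ be the quotients of $\Pi$ obtained by replacing $R$ with $R(\ell)$ and with $\prod_\ell R(\ell)$. For a subgroup $D\subset\Pi/R$, let $\Pi_D$ and $\Pi^0_D$ be its preimages in $\Pi$ and $\Pi^0$.

\begin{lem}\label{groups}
\begin{itemize}
\item[(i)] Let $J$ be the image of a homomorphism $\Theta_q\to\Pi^\nil$. Then $\mathrm{cd}_\ell\,J\leq1$ for odd $\ell$, and the map $J\to\Pi^{(2)}$ lifts to $\Pi$.
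\item[(ii)] Assume that $\Pi^0$ is free, and let $\rho:\Theta_q\to\Pi/R$ be a homomorphism that lifts to $\Pi/[R,R]$. Then $\rho$ lifts to $\Pi$, and its image has cyclic Sylow subgroups.
\end{itemize}
\end{lem}

\begin{proof}
(i) If $D\subset\Pi/R$ is an $\ell$-group, its preimage in $\Pi^{(\ell)}$ is the pro-$\ell$ completion $\Pi_D(\ell)$ of $\Pi^0_D$. By Kurosh's theorem, $\Pi_D^0$ is a free product of copies of $\z$ and $\z/2$, and it is free if $\ell$ is odd. An $\ell$-Sylow subgroup of $J$ embeds in some $\Pi_D(\ell)$, which gives the first assertion. If $J$ has no involution, then also $\mathrm{cd}_2\,J\leq1$, since a torsion-free pro-$2$ group has the same cohomological dimension as its open subgroups (cf.~\cite{Ser}). Then $J$ is projective and we are done.

Assume now that $J$ has an involution. We first check that \emph{every involution $c$ of $\Pi^{(2)}$ lifts to an involution of $\Pi$ and generates its own centralizer}. Let $D$ be generated by the image of $c$. In a free pro-$2$ product, an element of finite order is conjugate into a factor, and a non-trivial element of a factor has its centralizer in that factor (cf.~\cite{HR}). Applying this to $\Pi_D(2)$, we may assume that $c$ comes from an involution $c_0\in\Pi^0_D$. Let $g$ centralize $c$, and write $g=g_0r$ with $g_0\in\Pi^0$ and $r\in R(2)$. The involutions $c_0$ and $g_0^{-1}c_0g_0$ of $\Pi_D^0$ are conjugate in $\Pi_D(2)$. They have the same image in the abelianization modulo $2$, so they are conjugate in $\Pi^0_D$. As $c_0$ generates its centralizer in $\Pi^0$, we get $g_0\in\Pi_D^0$. Hence $g\in\Pi_D(2)$, and so $g\in\langle c\rangle$.

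Being metacyclic, $J$ is a semi-direct product $O\rtimes P$ of a group $O$ of odd order and a pro-$2$ group $P$. We view $P$ inside $\Pi^{(2)}$. The group $P\cap R(2)$ is free and solvable, hence trivial or isomorphic to $\z_2$. In the first case $P$ has a central involution, so $P=\z/2$. In the second case the centralizer of $P\cap R(2)$ in $P$ has index at most $2$ and no involution. It is then isomorphic to $\z_2$, and $P=\z_2\rtimes\{\pm1\}$.

The image $O'$ of $O$ in $\Pi^{(2)}$ is finite. Each involution of $P$ acts on it without non-trivial fixed points, hence by inversion. So $O'$ consists of commutators and lies in the image of $\langle\tau\rangle$. Let $J'$ be the quotient of $J$ by its intersection with the product of the $R(\ell)$ for $\ell\nmid2|O'|$. For $\ell$ dividing $|O'|$, an $\ell$-Sylow subgroup of $J'$ is isomorphic to $\z_\ell$. It is generated by $\tau_\ell$, because $\tau_\ell$ generates a non-trivial quotient of it, and it is inverted by the involutions of $P$. Thus $J'=C\rtimes\{\pm1\}$, where $C$ is a direct factor of $\hat\z$. This group is a retract of $\hat\z\rtimes\{\pm1\}$, the free profinite product of two groups of order $2$. Since involutions lift, so does $J'\to\Pi^{(2)}$.

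(ii) Let $\Lambda$ be the set of primes $\ell$ with $\rho(\tau_\ell)\neq1$. Fix $\ell\in\Lambda$ and put $D=\rho(\langle\tau_\ell,\varphi_\ell\rangle)$. The image of $\tau_\ell$ in $D^\ab$ is non-trivial, and the map $\langle\tau_\ell,\varphi_\ell\rangle\to D^\ab$ factors through the torsion-free group $\Pi_D^\ab$. Hence $\tau_\ell$ has infinite order in $\langle\tau_\ell,\varphi_\ell\rangle^\ab$, which means that $\varphi_\ell$ commutes with $\tau_\ell$. If $D$ were not cyclic, it would have a finite central extension in which the lifts of $\rho(\tau_\ell)$ and $\rho(\varphi_\ell)$ do not commute. This is impossible, because $\Pi_D/[R,R]$ maps over $D$ to any such extension.

So $D$ is cyclic, and $\ker\rho$ contains a primitive element $g^{(\ell)}$ of $\langle\tau_\ell,\varphi_\ell\rangle\cong\z_\ell^2$. If $q\equiv1\bmod\ell$, then $\varphi$ commutes with $\tau_\ell$. Otherwise $\varphi$ has no non-trivial fixed point on $D$, so $\rho(\varphi_\ell)=1$ and we take $g^{(\ell)}=\varphi_\ell$. In both cases $g^{(\ell)}$ commutes with $\varphi$. For $p\in\Lambda\smallsetminus\{\ell\}$, it acts on $\langle\tau_p\rangle$ through an automorphism of order prime to $p$ which fixes $\rho(\tau_p)\neq1$, hence trivially. The $g^{(\ell)}$ are therefore central modulo the $\tau_p$ with $p\notin\Lambda$. Dividing $\Theta_q$ by all these elements, we get a group whose $\ell$-Sylow subgroups are isomorphic to $\z_\ell$ for every $\ell$. This group is projective and $\rho$ factors through it.
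\end{proof}

\emph{From now on, $\cN$ denotes the class of finite abelian groups if $k$ is totally imaginary, and the class of finite nilpotent groups otherwise.}

\begin{pro}\label{force}
Let $E\to Q$ be a surjection of gerbes with kernel $N$, put $E^a=E/[N,N]$ and let $x_v\in E(k_v)$ be given for $v$ real. There are a surjection of gerbes $T\to E^a$ and a finite set $\Sigma_0$ of places such that:
\begin{itemize}
\item[(a)] the kernel of $T\to Q$ is in $\cN$;
\item[(b)] the images of the $x_v$ in $E^a$ lift to $T$;
\item[(c)] if $\sigma$ is a $k$-point of $Q$, if $v\notin\Sigma_0$ and if $z\in E^a_\sigma(k_v)$ lifts to $T$, then there is $y\in E_\sigma(k_v)$ such that $\beta(y)=\beta(z)$ for every $\beta\in\bra E^a_\sigma$ whose pullback to $E_\sigma$ is unramified.
\end{itemize}
\end{pro}

\begin{proof}
Put $A=N^\ab$ and let $n$ be the order of the band of $E$. Take a model $\bar E$ of level $M$, with $M$ totally imaginary and containing $\mu_n$. It induces models $\bar E^a$ and $\bar Q$. Let $\sigma$ and $\beta$ be as in (c). Denote by $\bar\sigma:\Gamma\to\bar Q$ the induced map and by $a:\Gamma\to\hat A$ a cocycle representing the class of $\beta$. Then:
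\begin{equation}\label{nr}
a(g)(\tau)=1\quad\text{if $g\in\Gamma_M$ and $\tau\in N$ commutes with a lift $\varphi\in\bar E$ of $\bar\sigma(g)$.}
\end{equation}
Indeed, there are infinitely many places whose Frobenius is $g$ on a field splitting $\bar\sigma$ and $a$. At almost all of them $(1,\varphi)$ and $(\tau,\varphi)$ define points of $E_\sigma$ at which $\beta$ vanishes, and \eqref{cup} gives the claim (compare \cite{LA19}). Taking $\varphi=1$, we see that $a$ is inflated from $\bar\sigma(\Gamma)$.

Choose $\Pi$ as above, with one factor $\z/2$ for each real place $v$, and a surjection $\Pi\to\bar E$ sending this factor onto the image of $x_v$. Let $R$ be the kernel of $\Pi\to\bar Q$. Let $\Pi'$ be $\Pi/[R,R]$ if $k$ is totally imaginary and $\Pi^\nil$ otherwise. Both $\bar E^a$ and $\bar T_0=\Pi/[R,R]R^n$ are finite quotients of $\Pi'$, and the second dominates the first. Put $m=n|\bar E|^2|\bar T_0|$. By compactness, there is a finite quotient $\bar T$ of $\Pi'$, dominating $\bar T_0$, with the following property. If a pair in $\bar T$ satisfies $\varphi\tau\varphi^{-1}=\tau^{q_0}$ with $q_0$ prime to $m|\bar T|$, then its image in $\bar T_0$ comes from a homomorphism $\Theta_q\to\Pi'$ with $q\equiv q_0\bmod m$.

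Put $T=\bar T\times_{\gal(M/k)}\Gamma$. Let $\Sigma_0$ consist of the places that are archimedean, ramify in $M$ or divide $m|\bar T|$. Then (a) and (b) hold. For (c), a lift $w$ of $z$ to $T$ gives a homomorphism $\Theta_q\to\Pi'$ with $q\equiv q_v\bmod m$. We distinguish two cases.

\paragraph*{The field $k$ has a real place.}
Let $J$ be the image of $\Theta_q$ in $\Pi^\nil$. Lemma \ref{groups}(i) gives a map $J\to\Pi\to\bar E$, and hence a tame pair. This is a point $y\in E_\sigma(k_v)$ with the same image as $z$ in $E^a/A_\odd$. Let $\bar J$ be the image of $(y,z):\Gamma_v\to\bar E\times\bar E^a$. It is a quotient of $J$. By \eqref{cup}, $\beta(y)-\beta(z)$ is inflated from a class in $H^2(\bar J,(\mu_n)_\odd)$. This class dies on $J$, since $\mathrm{cd}_\ell\,J\leq1$ for odd $\ell$. So the two generators of $\bar J$ lift, with their relation, to the corresponding extension of $\bar J$. The order of this extension divides $m$, and thus the class dies on $\Gamma_v$ as well.

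\paragraph*{The field $k$ is totally imaginary.}
Here we choose the model with more care. Start with a model $\bar E_0$ of level $M_0$ as above, inducing $\bar Q_0$. Since $\Gamma$ is torsion-free, we can take $\bar E$ to be a finer model with this property: for every prime $\ell\mid n$, any $\ell$-element of $\gal(M/k)$ acting non-trivially on $M_0$ has order divisible by the $\ell$-part of $n|\bar Q_0|$.

We claim that $a$ dies in $H^1(D,\Hom(R^\ab,\mu_n))$ for every cyclic $\ell$-subgroup $D$ of $\bar\sigma(\Gamma)$. We may assume $\ell\mid n$. As $R$ and $\Pi_D$ are free, the Hochschild-Serre differential identifies this group with $H^3(D,\mu_n)$. It sends the image of $a$ to $\pm a\cup e$, where $e\in H^2(\bar Q,A)$ is the class of $\bar E^a$. Both $a$ and $e$ are inflated from the image $D_0$ of $D$ in $\bar Q_0$. If $D$ acts non-trivially on $M_0$, the order of $\ker[D\to D_0]$ is divisible by the $\ell$-part of $n$, so the inflation $H^3(D_0,\mu_n)\to H^3(D,\mu_n)$ is zero. Otherwise, lift a generator of $D_0$ to $\varphi\in\bar E_0$ and put $N_0=\langle\varphi\rangle\cap N$. Then $e|_{D_0}$ comes from $H^2(D_0,N_0)$, while $a$ dies in $H^1(D_0,\hat N_0)$ by \eqref{nr} applied to $\bar E_0$. This proves the claim.

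By Lemma \ref{groups}(ii), the group $\bar\sigma(\Gamma_v)$ has cyclic Sylow subgroups, so $a$ dies in $H^1(k_v,\Hom(R^\ab,\mu_n))$. The same lemma lifts $\Theta_q\to\bar Q$ to $\Pi$. This gives a point $y\in E_\sigma(k_v)$, together with a lift to $\bar T_0$ of its image in $\bar E^a$. Comparing this lift with $w$, we see that the difference $d\in H^1(k_v,A)$ between $y$ and $z$ comes from $H^1(k_v,R^\ab/n)$. Hence $a\cup d=0$, and we conclude by \eqref{cup}.
\end{proof}

\section{Gerbes with simple band}\label{simple}
The hypothesis of the Main Theorem says nothing about gerbes without a point. The following result allows us to start.

\begin{pro}\label{neutral}
Let $E$ be a gerbe whose band is a product of non-abelian simple groups. If $E$ has real points, then it is neutral.
\end{pro}

When $\aut(S)\to\out(S)$ splits for each simple factor $S$, this is contained in \cite{LA22}. In the other cases we pass to supersolvable gerbes. We work over arbitrary number fields and use three standard operations on a gerbe $E$ with real points and band $F$.
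\begin{itemize}
\item[(O1)] If $E\to Q$ is a surjection and the images of the real points of $E$ come from $\sigma\in Q(k)$, then $E_\sigma$ has real points. By \eqref{real}, such a $\sigma$ exists if $Q$ is neutral with abelian band.
\item[(O2)] Suppose that $F=\prod_iF_i$ and that $E$ permutes the factors. Then $E$ is a product of Weil restrictions of the gerbes $N_E(F_i)/\prod_{j\neq i}F_j$, which are defined over finite extensions of $k$ (cf.~\cite{Sti}). These have real points, and $E$ is neutral if they are.
\item[(O3)] Suppose that $F=\tilde F/Z$ with $Z$ central, and that the action of $E$ on $F$ lifts to an action on $\tilde F$ extending the conjugation action of $F$. Then $E=\tilde E/Z$ for a gerbe $\tilde E$ with band $\tilde F$, which induces this action and has real points. Indeed, the obstruction to the existence of $\tilde E$ lies in $H^3(k,Z)$ (cf.~\cite[IV.8]{ML}) and vanishes at the real places, hence it is zero. Twisting $\tilde E$ by a suitable class in $H^2(k,Z)$ then makes the real points lift, by \eqref{real}.
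\end{itemize}

\subsection{Monomial gerbes}

\begin{lem}\label{two}
Let $E$ be a gerbe whose band $F$ is a dihedral or quaternion $2$-group of order at least $8$, with a cyclic subgroup $C$ of index $2$ which is normal in $E$. Then every family of real points of $E$ comes from a $k$-point.
\end{lem}

\begin{proof}
Since $E$ is supersolvable, it suffices to show that it has points at all finite places and that $\brnr E$ consists of constants. The set $F\smallsetminus C$ is a union of two conjugacy classes, each stable under inversion. The action of $\Gamma$ on them defines a quadratic \'etale algebra $K$, and $F^\ab=F/C^2=R_{K/k}(\z/2)$.

The group $E$ acts by conjugation on the four cosets of $C^4$ in $F\smallsetminus C$, through the affine group of $\z/4$. This identifies $F/C^2$ with the subgroup of maps $t\mapsto\pm t+2b$, which has a complement generated by $t\mapsto1-t$. Hence $E/C^2$ is neutral. Let $v$ be finite. A $k_v$-point of $E/C^2$ gives a point $\sigma$ of $E/C$. This defines an action of $\Gamma_v$ on $\hat C$, and a quadratic character $\lambda$ describing the action on $\hat C[4]$. By changing the point, we may multiply $\lambda$ by any norm from $K\otimes k_v$. As $k_v^*/k_v^{*2}$ has order at least $4$, we may assume $\lambda\neq1$. Then $H^0(k_v,\hat C)=\hat C[2]$, so $H^2(k_v,C)\to H^2(k_v,C/C^2)$ is injective by local duality. Therefore $\sigma$ lifts to $E$.

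Finally, let $\beta\in\brnr E\subset\bra E$ have class $a\in H^1(k,\hat F)=K^*/K^{*2}$. If $a\neq1$, then $a$ is a non-square unit at infinitely many places $w$ of $K$ of degree one over $k$. Let $v$ be the place below such a $w$, taken large, and let $\tau$ lie in the conjugacy class corresponding to $w$. This class is fixed by the Frobenius, so there is a tame pair $(\tau,\varphi)$. By \eqref{cup}, the values of $\beta$ at $(\tau,\varphi)$ and $(1,\varphi)$ differ by the Hilbert symbol of $a$ and a uniformizer at $w$. This symbol is non-trivial, a contradiction.
\end{proof}

Let $\ell$ be a prime and $C$ a cyclic $\ell$-group of order at least $3$. Let $W_1=\F_\ell\rtimes\F_\ell^*$ act on $\F_\ell$, and let $W_a=W_{a-1}\wr W_1$ act on $\ell^a$ points. Define $\det:C\wr W_a\to C$ as the product of the coordinates, multiplied by the sign of the permutation if $\ell=2$. Let $B_a$ be its kernel. A gerbe is \emph{monomial} if its band is $B_a$ and each of its elements acts on $B_a$ as an element of $(C\wr W_a)\rtimes\aut(C)$.

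\begin{lem}\label{monomial}
A monomial gerbe $E$ with real points is neutral.
\end{lem}

\begin{proof}
Assume first that $a=1$. If $\ell=2$, then $B_1$ is a quaternion group and Lemma \ref{two} applies. Let $\ell$ be odd. Then $B_1=A\rtimes W_1$ with $A=\ker[C^\ell\to C]$. If $\zeta$ generates the translations of $\F_\ell$, then $A\cong C\otimes\z[\zeta_\ell]$, with $\zeta$ acting as $\zeta_\ell$. The filtration by the $(\zeta-1)^iA$ shows that $E$ is supersolvable. The group $\F_\ell^*$ acts by homotheties on $\bar A=A/(\zeta-1)A\cong\F_\ell$, so $B_1^\ab=\F_\ell^*$. Moreover $E/A=W_1\times\Gamma$, where $\Gamma$ acts on $A$ through a character $\chi:\Gamma\to\aut(C)$. Let $e\in H^2(W_1\times\Gamma,A)$ be the class of $E$ and let $\omega:\Gamma\to\F_\ell^*$ be the cyclotomic character.

A cocycle $\lambda:\Gamma_v\to\mu_\ell\cong\F_\ell$ gives a $k_v$-point $(\lambda,\omega)$ of $E/A$. We claim that one of these points lifts to $E$. This is clear for archimedean $v$, so let $v$ be finite. If $\chi\not\equiv\omega\bmod\ell$ on $\Gamma_v$, take $\lambda=0$. Indeed, $H^2(\F_\ell^*\times\Gamma_v,A)=H^2(k_v,C(\chi))$, and this vanishes by duality.

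Suppose that $\chi\equiv\omega$ on $\Gamma_v$, and let $\lambda$ have a non-zero class. Some element $g$ of an $\ell$-Sylow subgroup of $\Gamma_v$ then maps to a non-trivial translation. It acts on $\hat A$ as $u\zeta^j$ with $u\equiv1\bmod\ell$ and $\ell\nmid j$, and $u\zeta_\ell^j-1$ is a uniformizer of $\z_\ell[\zeta_\ell]$. So the invariants of $\hat A$ come from the dual of $\bar A$, and $H^2(k_v,A)=H^2(k_v,\bar A)$ by duality. Here $\bar A\cong\mu_\ell^{\otimes2}$, so this group is zero if $\omega\neq1$ on $\Gamma_v$. If $\omega=1$ on $\Gamma_v$, consider the image of $e$ in $H^2(\F_\ell\times\Gamma_v,\bar A)$. Its restriction to $\F_\ell$ vanishes because $B_1$ is split. Its restriction to $\Gamma_v$ vanishes because it is fixed by $\F_\ell^*$. By the K\"unneth formula, the obstruction at $\lambda$ is $\lambda\cup c$ for a fixed $c\in H^1(k_v,\F_\ell)$. Since $\dim H^1(k_v,\F_\ell)\geq2$, it vanishes for some $\lambda\neq0$. This proves the claim.

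The local points just obtained all lie above the $k$-point $\omega$ of $E/[B_1,B_1]$. They are thus orthogonal to $\bra E$, which contains $\brnr E$. Hence $E$ is neutral. Note that no hypothesis on real points was needed for odd $\ell$.

Let now $a\geq2$. The subgroup $B_{a-1}^\ell$ is normal in $E$. The quotient is a monomial gerbe with band $B_1$ if $\ell$ is odd, and a dihedral gerbe as in Lemma \ref{two} if $\ell=2$. Choose a $k$-point of it, with the given real components if $\ell=2$. By (O2), the fiber is a product of Weil restrictions of monomial gerbes with band $B_{a-1}$, which have real points if $\ell=2$. We conclude by induction, carried out without hypothesis on real points when $\ell$ is odd.
\end{proof}

We write $\SL_n^+=\sln$ and $\SL_n^-=\mathrm{SU}_n$, for the standard hermitian form, and similarly $\PGL_n^\varepsilon$. For these groups, $\Phi$ denotes the group of automorphisms generated by the entrywise Frobenius and, if $n\geq3$, the inverse transpose.

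\begin{cor}\label{small}
Let $q$ be an odd prime power. Let $E$ be a gerbe with real points whose band $F$ is $\SL_2(q)$, or $\SL_4^\varepsilon(q)$ with $q\equiv\varepsilon\bmod4$. Then $E$ is neutral.
\end{cor}

\begin{proof}
Suppose that $E$ acts on a set of odd cardinality on which $F$ is transitive. Then a stabilizer is a gerbe, and it has real points because involutions have fixed points (compare \cite[Prop.~3.1]{HLL}). For $\SL_2(q)$, take the set of pairs formed by a $2$-Sylow subgroup, which is a quaternion group, and a cyclic subgroup of index $2$ in it. The stabilizer in $F$ is the Sylow subgroup, and Lemma \ref{two} applies. For $\SL_4^\varepsilon(q)$, let $C$ be the $2$-part of $\mu_{q-\varepsilon}(\bar\F_q)$. The subgroup $((C\wr W_2)/C)\rtimes\Phi$ has odd index in $\aut(F)=\PGL_4^\varepsilon(q)\rtimes\Phi$ and surjects onto $\out(F)$. Its preimage in $E$ is monomial, and Lemma \ref{monomial} applies.
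\end{proof}

\subsection{Proof of Proposition \ref{neutral}}
By (O2), we may assume that the band $S$ is simple. Then $E=\aut(S)\times_{\out(S)}\Gamma$, which is neutral if $\aut(S)\to\out(S)$ splits. This is the case for the sporadic groups, for the alternating groups other than $A_6\cong\mathrm{PSL}_2(9)$, and for the groups of type $D_n^\varepsilon(q)$ with $n$ odd and $q\equiv-\varepsilon\bmod4$ (cf.~\cite{LMM}). We are left with groups of Lie type and with the Tits group.

For $S$ of Lie type, we have $\aut(S)=S^*\rtimes\Phi$, where $S^*$ is the group of inner-diagonal automorphisms and $\Phi$ consists of the field and graph automorphisms and their products (cf.~\cite[\S2.5]{GLS}). We may assume that $D=S^*/S$ is non-trivial. Then $S=G(q)/Z(q)$ and $S^*=(G/Z)(q)$, where $G$ is a simply connected group over $\F_q$ with center $Z$, and $D=H^1(\F_q,Z)$. The type of $G$ is $A_{n-1}^\varepsilon$ or $E_6^\varepsilon$, or else $q$ is odd and the type is $B_n$, $C_n$, $E_7$ or $D_n^\varepsilon$.

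The outer action $\Gamma\to D\rtimes\Phi$ consists of a homomorphism $\Gamma\to\Phi$ and a cocycle $c:\Gamma\to D$. We have
\[E=\{(s,g)\in S^*\rtimes\Gamma:\ sS=c(g)\},\]
and we must lift the class of $c$ to $H^1(k,S^*)$. Call a real place $v$ \emph{semilinear} if $\Gamma_v$ acts non-trivially on $\F_q$. At such a place $H^1(k_v,S^*)=1$, by Galois descent and Lang's theorem. Since $E$ has real points, we get
\begin{equation}\label{semi}
c_v=0\ \text{ in }H^1(k_v,D)\text{ for every semilinear real place }v.
\end{equation}

\paragraph*{Type $A$.}
Here $S^*=\PGL_n^\varepsilon(q)$, with $\Phi$ as before Corollary \ref{small}. The determinant identifies $D$ with $C/C^n$, where $C=\mu_{q-\varepsilon}(\bar\F_q)$. We prove that \eqref{semi} implies that $c$ lifts, whether or not $S$ is simple. Using Kronecker products of matrices, we reduce to $n=\ell^a$, keeping the same $\Phi$. We then replace $C$ by its $\ell$-part. If $|C|\leq2$, the map $t\mapsto\mathrm{diag}(t,1,\dots,1)$ is an equivariant section of $S^*\to D$.

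Otherwise, let $E_1$ be the intersection of $E$ with $((C\wr W_a)/C)\rtimes\Gamma$. It is a gerbe whose band is $B_a$ modulo scalars. By (O3) and Lemma \ref{monomial}, it suffices to find a point of $E_1$ at each real place $v$. This is clear if $c_v=0$, so assume that $\ell=2$ and that $v$ is not semilinear. If complex conjugation acts as the inverse transpose, then every diagonal matrix is a cocycle, so $c_v$ lifts. If it acts trivially, we must lift the element of order $2$ of $D$ to an involution. Take $\mathrm{diag}(-1,1,\dots,1)$ if $|C|\leq n$, and otherwise $\left(\begin{smallmatrix}0&I\\-sI&0\end{smallmatrix}\right)$ with $s$ a generator of $C$.

\paragraph*{Types $B_n$, $C_n$, $E_7$ and $E_6$.}
We number the simple roots as in Bourbaki. In the first three types, $Z$ is generated by a product of elements $\alpha_i^\vee(-1)$ for pairwise orthogonal simple roots. The indices are $i=n$, the odd $i$, and $i=2,5,7$, respectively. The diagonal map from $\SL_2$ to the corresponding root subgroups is defined over the prime field and is an isomorphism on centers. In type $E_6$, the diagonal map from $\SL_3^\varepsilon$ to the subgroups with simple roots $(\alpha_1,\alpha_3)$ and $(\alpha_5,\alpha_6)$ is an isomorphism on centers, and it commutes with the pinned graph automorphisms. In each case we get a map from $\PGL_2(q)\rtimes\Phi$ or $\PGL_3^\varepsilon(q)\rtimes\Phi$ to $\aut(S)$ which induces an isomorphism on $D\rtimes\Phi$. So we are reduced to type $A$. For $E_6$ the condition \eqref{semi} is empty, since $|D|=3$, so the choice of the complement $\Phi$ does not matter.

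\paragraph*{Type $D_n$, $n\geq4$.}
Let $P$ be the standard parabolic subgroup obtained by deleting the nodes $2,4,\dots,2j$, where $j=\lfloor n/2\rfloor-1$. Let $M$ be its standard Levi subgroup and put $L=[M,M]$. These groups are stable under $\Phi$. The center $Z$ is generated by products of values of the $\alpha_i^\vee$ with $i$ odd or $i\geq n-1$, so $Z\subset L$. The group $L(q)$ is a product of groups $\SL_2(q)$ or $\SL_2(q^2)$ and, if $n$ is odd, of one group $\SL_4^\varepsilon(q)$. In the latter case we may assume $q\equiv\varepsilon\bmod4$. Let $E_1$ be the intersection of $E$ with $(M/Z)(q)\rtimes\Gamma$. It is a gerbe with band $M(q)/Z(q)$.

We claim that $E_1$ has real points. At semilinear places this follows from \eqref{semi}. At another real place, a point of $E$ gives an $\F_q$-automorphism $\theta$ of $G$ with $\theta^2=1$. Up to triality, $\theta$ is induced by a similitude $g$ of the natural quadratic space, with $g^2$ scalar. By the Chevalley-Warning theorem, in dimension at least $5$ there is $u\neq0$ with $(u,u)=(u,gu)=0$. The span of $u$ and $gu$ is totally isotropic and $g$-stable. If it is a line, then $g$ is diagonalizable and we repeat the argument in $u^\perp/\langle u\rangle$. In this way we find a $g$-stable totally isotropic plane whenever the dimension is at least $8$. By induction, $g$ stabilizes an isotropic flag with dimensions $2,4,\dots,2j$. So, after conjugation by $S$, the automorphism $\theta$ normalizes $P$. The unipotent radical of $P$ has an odd number of $\F_q$-points, so a further conjugation by one of them brings $\theta$ into $(M/Z)(q)\rtimes\Phi$. This proves the claim.

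Apply (O1) to $E_1\to(M/L)(q)\rtimes\Gamma$. We get a gerbe with real points and band $L(q)/Z(q)$. It is neutral by (O3), (O2) and Corollary \ref{small}.

\paragraph*{The Tits group.}
Here $\out(S)$ has order $2$. If the outer action is non-trivial at a real place, then a real point splits $\aut(S)\to\out(S)$ and we are done. Otherwise $E$ is the direct product $S\times\Gamma_v$ above each real $v$. The group $S$ has a single conjugacy class of maximal subgroups $S'\cong\mathrm{PSL}_2(25)$ (cf.~\cite{Atlas}). So $N_E(S')$ is a gerbe with band $S'$ and with real points, and it is neutral by the case of type $A$.\qed

\section{Proof of the Main Theorem}\label{proof}
Recall that the class $\cN$ was defined in section \ref{tame}. For a finite simple group $S$, consider the following statement.
\begin{itemize}
\item[$(\mathrm H_S)$] The variety $\sln/F$ satisfies BM whenever $F$ is an extension of a simple $k$-group, whose geometric points form a power of $S$, by a $k$-group whose geometric points form a group in $\cN$.
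\end{itemize}
These varieties have a $k$-point, so $(\mathrm H_S)$ is a statement on weak approximation only.

\begin{thm}\label{MainThm}
Let $k$ be a number field.
\begin{itemize}
\item[(i)] Let $V$ be a homogeneous space of $\sln$ with finite geometric stabilizer $F$. If $(\mathrm H_S)$ holds for every composition factor $S$ of $F$, then $V$ satisfies BM.
\item[(ii)] Let $V=G/H$ with $G$ connected linear. If $(\mathrm H_S)$ holds for the cyclic groups $S$ and for the composition factors of $H^{\mathrm f}(\bar k)$, then $V$ satisfies BM.
\item[(iii)] If $(\mathrm H_S)$ holds for every $S$, then every homogeneous space of a connected linear $k$-group satisfies BM.
\end{itemize}
\end{thm}

\begin{rem}
By \cite[Thm.~1.1]{Dem}, every gerbe with solvable band satisfies BM. So $(\mathrm H_S)$ holds for $S$ cyclic. The proof below does not use this result.
\end{rem}

\begin{proof}
By Theorem \ref{known}, it is enough to prove (i). We argue by induction on $|F|$, the case $F=1$ being trivial. Let $E$ be the gerbe of $V$, let $x\in E\BM$ and let $\Sigma$ contain the archimedean places. We first choose a simple quotient $Q$ of $E$ (step 0) and extend the hypothesis to extensions of $Q$ that may have no point (step 1). We then remove the transcendental Brauer classes of the fibers of $E\to Q$ (step 2), find a fiber with a suitable Brauer-Manin point (step 3) and apply the induction hypothesis to it (step 4).

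\paragraph*{Step 0: Choice of a simple quotient.}
Let $N$ be maximal among the proper subgroups of $F$ that are normal in $E$, and put $Q=E/N$. The band of $Q$ is a power of a composition factor $S$ of $F$. Since $Q\BM\neq\emptyset$, the gerbe $Q$ is neutral, by Borovoi's theorem if $S$ is cyclic and by Proposition \ref{neutral} otherwise. By maximality of $N$, any $k$-point of $Q$ makes its band a simple $k$-group. Thus $(\mathrm H_S)$ implies that \emph{every neutral extension of $Q$ by a group in $\cN$ satisfies BM}.

\paragraph*{Step 1: Every extension of $Q$ by a group in $\cN$ satisfies BM.}
Let $P$ be such an extension. We argue by induction on the order of its kernel, the case $P=Q$ being covered by step 0. Let $A$ be the center of the kernel and $n$ its exponent. The gerbe $Q'=P/A$ satisfies BM by induction. Let $e\in H^2(Q',A)$ be the class of $P$. Let $p\in P\BM$ and let $\Sigma'$ be a finite set of places containing the archimedean ones.

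We embed $P$ into a neutral gerbe. Let $\Delta$ be the image of $Q'$ in $\aut(\hat A)$. A set of generators of $H^1(\Delta,\hat A)$ gives an extension of $(\z/n)[\Delta]$-modules, and a dual extension of $Q'$-modules,
\[0\to\hat A\to\hat B\to(\z/n)^s\to0,\qquad 0\to\mu_n^s\to B\to A\to0,\]
such that the connecting map $(\z/n)^s\to H^1(\Delta,\hat A)$ is surjective. Choose $\sigma_0\in Q'(k)$ agreeing with the image of $p$ at the real places. The class $\sigma_0^*e\in H^2(k,A)$ vanishes at these places. By \eqref{real} for $\mu_n^s$, it lifts to a class $b\in H^2(k,B)$ which also vanishes there. By Lemma \ref{cover}, $b$ dies over a covering algebra $K$. Put $I=\Hom_k(K,\bar k)$ and
\[A'=\mathrm{Map}(I,B)/\mu_n^s,\]
where $\mu_n^s$ is embedded as constant maps. The constant maps also give an inclusion $A\subset A'$, along which we form the pushout $\iota:P\to P'$. By Shapiro's Lemma, $b$ dies in $H^2(k,\mathrm{Map}(I,B))$, so $\sigma_0$ lifts to $P'$. The kernel of $P\to Q$ acts trivially on $A'$, so the kernel of $P'\to Q$ is still in $\cN$. By step 0, $P'$ satisfies BM.

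Enlarge $\Sigma'$ so that $\Gamma_v$ has a fixed point in $I$ for every $v\notin\Sigma'$. By Lemma \ref{hilbert}, there is a $k$-point $\sigma'$ of $P'$ which agrees with $\iota(p)$ on $\Sigma'$ and surjects onto $\Delta$. Let $\sigma$ be its image in $Q'$. We define local points $y_v$ of $P_\sigma$. For $v\in\Sigma'$, let $y_v$ be a conjugate of $p_v$ lying above $\sigma$ and such that $\iota(y_v)=\sigma'$ in $P'_\sigma(k_v)$. For $v\notin\Sigma'$, evaluation at a fixed point of $I$ is a $\Gamma_v$-equivariant retraction $A'\to A$. It induces a retraction $r_v:P'_\sigma\to P_\sigma$ over $k_v$, and we put $y_v=r_v(\sigma')$.

Let $\beta\in\brnr P_\sigma$. It is algebraic, and its class $a\in H^1(k,\hat A)$ vanishes at almost all places, by \eqref{cup} and local duality. By Chebotarev's theorem, $a$ is inflated from $\Delta$. It is therefore the coboundary of an element of $(\z/n)^s$. The dual of the sequence
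\[0\to\mu_n^s\to\mathrm{Map}(I,B)\to A'\to0\]
sends this element to a class $a'\in H^1(k,\hat A')$ which maps to $a$. Choose $\beta'\in\bra P'_\sigma$ with class $a'$ and with $\iota^*\beta'=\beta$. For $v\notin\Sigma'$ we have $a'=r_v^*a$ over $k_v$, because evaluation is the identity on $\mu_n^s$. So $\beta'-r_v^*\beta$ is constant over $k_v$. It vanishes at $\iota(y_v)$, hence it is zero. Thus $\beta(y_v)=\beta'(\sigma')$ in $\br k_v$ for \emph{every} place $v$, and $(y_v)\in P_\sigma\BM$ by global reciprocity. As $P_\sigma$ has abelian band, it has a $k$-point agreeing with $(y_v)$ on $\Sigma'$. This proves that $P$ satisfies BM.

\paragraph*{Step 2: Removal of the transcendental classes.}
We go back to $E\to Q$ and its kernel $N$. Let $\tilde N\to N$ be a Schur cover, with central kernel $Z$. The map $H^2(N,\q/\z)\to H^2(\tilde N,\q/\z)$ is zero. Take a model $E/U$ whose level is totally imaginary. We have $NU=N\times U$, and the class of $\tilde N$ inflates to a class in
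\[H^2(NU,Z)=H^2(E,\mathrm{Map}(E/NU,Z)).\]
Let $E'\to E$ be the corresponding extension. The real components of $x$ lift to $E'$, since their images act freely on $E/NU$. Moreover, the preimage of $N$ in $E'$ maps to $N$ through $\tilde N$.

Proposition \ref{lift} now gives a gerbe $E_1=R_{K_1}(E'/E)$ and a family $x_1\in E_1\BM$ lifting $x$ on $\Sigma$. The kernel $N_1$ of $E_1\to Q$ still maps to $N$ through $\tilde N$. Hence, for every $k$-point $\sigma$ of $Q$, the pullback of $\br E_\sigma$ to $E_{1,\sigma}$ is contained in $\bra E_{1,\sigma}$.

\paragraph*{Step 3: Construction of a fiber with a Brauer-Manin point.}
Put $E_1^a=E_1/[N_1,N_1]$. Let $T\to E_1^a$ and $\Sigma_0$ be given by Proposition \ref{force} for $E_1\to Q$ and the real components of $x_1$. By (b), Proposition \ref{lift} applies to the surjection $E_1\times_{E_1^a}T\to E_1$. It gives a covering algebra $K_2$ and a Brauer-Manin point $(x_2,t)$ of
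\[E_1\times_{E_1^a}T',\qquad T'=R_{K_2}(T/E_1^a),\]
such that $x_2$ agrees with $x_1$ on $\Sigma$. The kernel of $T'\to Q$ embeds into a power of the kernel of $T\to Q$, so it is in $\cN$ by (a). By step 1, $T'$ satisfies BM.

Let $\Sigma_1$ be the union of $\Sigma$, of $\Sigma_0$ and of the set of places $v$ at which $K_2\otimes k_v$ has no factor $k_v$. Choose a $k$-point of $T'$ agreeing with $t$ on $\Sigma_1$, and let $z$ and $\sigma$ be its images in $E_1^a$ and $Q$. We define local points $y_v$ of $E_{1,\sigma}$. For $v\in\Sigma_1$, let $y_v$ be a conjugate of $x_{2,v}$ lying above $z$. For $v\notin\Sigma_1$, the point $z$ lifts to $T$ over $k_v$, and we let $y_v$ be given by (c).

Let $\beta\in\brnr E_\sigma$. Its pullback to $E_{1,\sigma}$ is unramified, and it is algebraic by step 2. So it comes from some $\beta^a\in\bra E^a_{1,\sigma}$. By construction, $\beta(y_v)=\beta^a(z)$ in $\br k_v$ for every $v$. By global reciprocity, the image $y$ of $(y_v)$ in $E_\sigma$ lies in $E_\sigma\BM$. Its image in $E$ agrees with $x$ on $\Sigma$.

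\paragraph*{Step 4: Conclusion.}
The band $N$ of $E_\sigma$ is smaller than $F$, and its composition factors are among those of $F$. By induction, $E_\sigma$ has a $k$-point agreeing with $y$ on $\Sigma$. Its image in $E(k)$ agrees with $x$ on $\Sigma$, as required.
\end{proof}

\section{Two consequences}\label{cons}
In this section we use Demeio's theorem on solvable bands. First, the conjecture over all number fields reduces to a statement over $\q$.

\begin{cor}
Assume that $(\mathrm H_S)$ holds over $\q$ for every non-abelian finite simple group $S$. Then every homogeneous space of a connected linear group over any number field satisfies BM.
\end{cor}

\begin{proof}
By Theorem \ref{MainThm} and the remark following it, it suffices to prove $(\mathrm H_S)$ over $k$ for non-abelian $S$. Let $F$ be a $k$-group as in $(\mathrm H_S)$. A $k$-group with geometric points $S^r$ is simple exactly when $\Gamma$ permutes the factors transitively, so $R_{k/\q}F$ is a $\q$-group as in $(\mathrm H_S)$. The variety $R_{k/\q}(\sln/F)$ has the same gerbe as $\SL_m/R_{k/\q}F$, hence it satisfies BM. Weil restriction preserves the Brauer-Manin set of a smooth projective variety which is geometrically simply connected (cf.~\cite[Thm.~3.1]{CH}). Applying this to a compactification of $\sln/F$, we see that $\sln/F$ satisfies BM.
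\end{proof}

Second, the proof gives an unconditional statement on the Hasse principle.

\begin{cor}
Let $V$ be a homogeneous space of $\sln$ whose finite geometric stabilizer is an extension of a solvable group by a product of non-abelian simple groups. If $V\BM\neq\emptyset$, then $V(k)\neq\emptyset$.
\end{cor}

\begin{proof}
Let $E$ be the gerbe of $V$ and $N$ the last term of the derived series of its band. Steps 2 and 3 only use that the extensions of $Q$ by groups in $\cN$ satisfy BM. For $Q=E/N$ this holds by Demeio's theorem. So some fiber $E_\sigma$ has points everywhere locally, and it is neutral by Proposition \ref{neutral}.
\end{proof}

\end{document}
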